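\documentclass[10pt]{amsart}
\usepackage{amsmath,amssymb,amsthm}

\def\les{\lesssim}
\def\R{\mathbb{R}}
\def\C{\mathbb{C}}
\def\Z{\mathbb{Z}}
\def\T{\mathbb{T}}
\def\HH{\mathbb{H}}
\def\Sph{\mathbb{S}}
\def\Sch{\mathcal{S}}
\def\I{\mathcal{I}}
\def\Bes{\dot B^{\frac n2}_{2,1}}
\def\dv{\operatorname{div}}
\def\re{\operatorname{Re}}
\def\im{\operatorname{Im}}
\def\beq{\begin{equation}}
\def\eeq{\end{equation}}

\newtheorem{t1}{Theorem}
\newtheorem{l1}{Lemma}
\newtheorem{p1}{Proposition}

\begin{document}
\title[Blow-up for Schr\"odinger Maps and wave maps]{Blow-up results for Schr\"odinger Maps and wave maps in dimensions $n \geq 3$}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We study Schr\"odinger Maps and wave maps with large data in $n+1$ dimensions, $n\geq 3$. We construct a Schr\"odinger Map into a compact K\"ahler manifold which blows up in finite time while staying bounded in the critical space $\Bes$. We also prove that smooth wave maps into the hyperbolic plane can blow up in finite time, for every $n \geq 3$.
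\end{abstract}

\maketitle

\section{Introduction}

This paper asks what survives, for large data, of the critical theory of Schr\"odinger Maps and of the wave map theory on which it is modeled. We first recall the equations.

Let $(M,g,J)$ be a K\"ahler manifold. A Schr\"odinger Map is a solution $u:\R\times\R^n\to M$ of
\beq\label{SM}
J\partial_t u+\sum_{j=1}^n\nabla_j\partial_j u=0 .
\eeq
In holomorphic coordinates this is the derivative Schr\"odinger equation
\[
iu_t+\Delta u+\sum_j\Gamma(u)(\partial_ju,\partial_ju)=0 .
\]
A wave map into a Riemannian manifold is a solution of
\beq\label{WM}
-\nabla_t\partial_t w+\sum_{j=1}^n\nabla_j\partial_j w=0 .
\eeq
For both equations the scaling exponent is $\frac n2$, so the conserved energy is supercritical when $n\geq3$.

Small data are well understood. Tataru \cite{ta1}, \cite{ta2} proved global well-posedness for \eqref{WM} in the critical Besov space. Bejenaru \cite{be}, following that model, and Ionescu and Kenig \cite{ik} obtained the corresponding result in $\Bes$ for \eqref{SM}, with $M=\Sph^2$ and $n\geq3$. It was extended to $\dot H^{\frac n2}$ in \cite{bik}, \cite{bikt}, and to compact K\"ahler targets by Li \cite{li1}, \cite{li2}. For large data in dimension two we refer to \cite{mrr}, \cite{pe}, \cite{jxyz} for blow-up and to \cite{wei2} for solitary waves.

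For a supercritical equation there are two natural candidates to replace smallness: an a priori bound on the critical norm, and a defocusing sign. We show that the first does not give regularity for \eqref{SM}, and that the second does not give regularity for \eqref{WM}.

A bound on the critical norm is known to prevent blow-up for the Navier--Stokes equations \cite{ess} and for several defocusing Schr\"odinger equations \cite{km}, \cite{kv}. Under symmetry assumptions the same holds for some focusing equations \cite{mr}, \cite{dkm} and for wave maps \cite{dl}. Even in the type II solutions of \cite{mrr2}, which concentrate a soliton, the critical norm diverges. There is a simple reason to expect this. A bubble of size $\lambda$ carries energy $\lambda^{n-2}$, and it must radiate a fixed fraction of it whenever $\lambda$ is halved. If the radiation has frequency $\lambda^{-1}$, each step leaves behind a fixed amount of critical norm.

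Our strategy is to make the bubble radiate at a much lower frequency. It has three parts.

\begin{itemize}
\item (\emph{profile}) We start from a soliton with two internal phases, which rotate at nearly the same speed.

\item (\emph{radiation}) The slow beat between the phases, of relative frequency $\nu$, drives a linear wave. This removes the required energy at a cost of only $\nu^{\frac{n-2}4}$ in the critical norm. We let $\nu\to0$ through resonant values, so that the actions of the two phases can decrease along with the energy.

\item (\emph{metric}) The resulting map solves the linear equation outside a shrinking annulus. We choose the K\"ahler potential near the image of the annulus so that \eqref{SM} holds there too. The only obstructions are conservation laws.
\end{itemize}

The idea of choosing the solution first and the nonlinearity afterwards, subject to conservation laws, is due to Tao \cite{tao1}, \cite{tao2}. He used it to construct discretely self-similar solutions of semilinear systems. Our first result is the following.

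\begin{t1}\label{T1}
Let $n\geq3$. There are a smooth K\"ahler metric on $\C^6$, Euclidean outside a compact set, a time $T>0$, and a radial solution $u\in C^\infty([0,T);\Sch(\R^n;\C^6))$ of \eqref{SM} for this metric, such that
\[
\sup_{0\leq t<T}\|u(t)\|_{\Bes}<\infty
\qquad\text{and}\qquad
\|\nabla u(t)\|_{L^\infty}\gtrsim \frac1{T-t}.
\]
\end{t1}

Repeating the metric periodically gives a compact target, namely a complex torus. Since $\Bes\subset\dot H^{\frac n2}$, the critical Sobolev norm is bounded as well.

We turn to the sign condition, which for maps means negative curvature. For $n=2$, wave maps into the hyperbolic plane $\HH^2$, or into a compact negatively curved manifold, are globally regular \cite{ks}, \cite{st}. For $n=3$, wave maps into spheres can blow up \cite{sh}. With negative curvature, blow-up was obtained for specially constructed targets by Cazenave, Shatah and Tahvildar-Zadeh \cite{cst} for $n=7$, by Donninger and Glogi\'c \cite{dg} for $n\geq8$, and recently by Wei \cite{wei1} for $n=6$. To our knowledge the dimensions $3,4,5$ were open, as was the target $\HH^2$ for every $n\geq3$.

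\begin{t1}\label{T2}
a) For an unbounded set of constants $c>0$ there is a smooth radial wave map $w$ from the cone $\{0\leq t<1,\ |x|\leq1-t\}\subset\R^{1+3}$ into $\HH^2$ with
\[
|\partial_tw(t,0)|=\frac c{1-t}.
\]

b) For every $n\geq3$ there are smooth data for wave maps $\R^{1+n}\to\HH^2$, constant and with zero velocity outside a ball, which have no global smooth solution.
\end{t1}

By composition with a totally geodesic immersion, the same holds for every complete hyperbolic manifold of dimension at least two, compact or not.

The solutions in Theorem \ref{T2} are self-similar up to a translation along a geodesic of the target. Self-similarity up to isometries has been used in the study of gravitational collapse, see \cite{ehh}. We find our profiles near the singular solution $t+i|x|$ in the upper half plane. Matching near a singular solution is a known way to produce self-similar profiles, see \cite{bi}, \cite{crs}.

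The metric in Theorem \ref{T1} is built for the purpose, and we do not know whether such a solution exists for $M=\Sph^2$. We make no claim about the stability of the solutions in either theorem.

The paper is organized as follows. Section \ref{ND} fixes the notation and Section \ref{LE} contains the linear estimates. Section \ref{DP} defines the profile, Section \ref{CL} modulates it according to the conservation laws, and Section \ref{CM} constructs the metric and completes the proof of Theorem \ref{T1}. Section \ref{WS}, which is independent of the others, proves Theorem \ref{T2}. One computation is postponed to the Appendix.

\section{Notations and definitions}\label{ND}

We write $A\les B$ if $A\leq CB$, and $A\approx B$ if $A\les B\les A$. On $\C^m$ we use the real inner product $\langle Z,Z'\rangle=\re\sum Z_j\bar Z_j'$. We fix an even cutoff $0\leq\eta\leq1$, supported in $(-1,1)$ and equal to $1$ near $0$.

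Radial functions on $\R^n$ are written as functions of $y\geq0$, and smoothness is always meant on $\R^n$. We put
\[
d\mu=y^{n-1}dy,\qquad \dv f=y^{1-n}\partial_y(y^{n-1}f).
\]
We denote by $\mathsf J$ the radial solution of $\Delta\mathsf J+\mathsf J=0$ with $\mathsf J(0)=1$.

Fix a real, smooth, $1$-periodic function $\psi$ whose restriction to $[0,1]$ has compact support in $(0,\frac12)$ and satisfies $\int_0^1\psi^2=1$. For $s>1$ define
\[
b=\frac{\psi(\log s)^2}{s},\qquad \lambda=\exp\Big(-\int_1^sb\Big),\qquad t=-\int_s^\infty\lambda^2,\qquad \beta=\frac1{\log s}.
\]
Then $\lambda\approx|t|\approx s^{-1}$, and the blow-up time will be $t=0$. The scale $\lambda$ changes only on the intervals $I_k=[e^k,e^{k+\frac12}]$, where it decreases from $e^{-k}$ to $e^{-k-1}$. Only large values of $s$ matter.

Let $y=|x|/\lambda$. If $u=e^{i\theta(s)}U(s,y)$ and $\theta'=\varpi$, then
\beq\label{Lw}
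\lambda^2(i\partial_t+\Delta)u=e^{i\theta}L_\varpi U,\qquad L_\varpi=i\Lambda+\Delta-\varpi,\qquad \Lambda=\partial_s+by\partial_y .
\eeq

We say that $f(s)\in S^p$ if
\[
|\partial_s^jf|\leq C_{j,\epsilon}\,s^{p-j+\epsilon}\qquad\text{for all }j\geq0,\ \epsilon>0 .
\]
For functions of $(s,y)$ we write $S^p(\Sch)$ if this holds in every Schwartz seminorm, and $S^p_{loc}$ if it holds in every $C^m$ norm on every ball. The operator $\Lambda$ lowers the order by one.

We say that $f$ is \emph{flat} if $(s\partial_s)^jf=O(\beta^N)$ for all $j,N$, together with all derivatives in any other variables. Since $\partial_\beta=-\beta^{-2}s\partial_s$, this means that $f$, as a function of $\beta$, extends smoothly by zero to $\beta\leq0$. Every element of $S^p$ with $p<0$ is flat. In particular $b$ and $\beta'$ are flat.

Finally, for a real function $K$ on $\C^6$ we set
\[
g_K(X,Y)=\tfrac14\big(D^2K(X,Y)+D^2K(iX,iY)\big),\qquad \Omega_K(X,Y)=g_K(iX,Y).
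\]
Then $\Omega_K=-\frac14d(dK\circ i)$, and $g_K$ is a K\"ahler metric wherever it is positive. The potential $|Z|^2$ gives the Euclidean metric.

\section{Linear Estimates}\label{LE}

In this section $\chi\in C_0^\infty(\R^n)$ is real and radial. We need exact solutions of the linear equation of two kinds. The first kind follows the bubble.

\begin{p1}\label{core}
Let $\varpi(s)$ be real, and assume that $\varpi-\varpi_0$ is flat for a constant $\varpi_0$.

a) If $\varpi_0>0$ and $a\in S^0$, there is $U$ such that
\[
L_\varpi U=-a\chi,\qquad U-a(\varpi-\Delta)^{-1}\chi\in S^{-1}(\Sch).
\]

b) If $\varpi_0<0$ and $y_*>0$, there is $U$ such that
\[
L_\varpi U=0\ \text{ for }y\leq y_*,\qquad U-\mathsf J(\sqrt{-\varpi}\,y)\in S^{-1}_{loc}.
\]
\end{p1}

\begin{proof}
Let $U^0$ be the indicated leading term, and solve successively
\[
(\Delta-\varpi)U^{j+1}=-i\Lambda U^j .
\]
In a) we take the Schwartz solution, and in b) the smooth radial solution which vanishes at $y=0$. Then $U^j$ has order $-j$. By Borel's construction there is an asymptotic sum $\tilde U\sim\sum U^j$. It solves the equation up to an error $\mathsf r$ of order $-\infty$. In b) we multiply $\mathsf r$ by a cutoff equal to $1$ for $y\leq y_*$, so that in both cases $\mathsf r\in S^{-\infty}(\Sch)$.

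In the variables $(t,x)$, the function $\lambda^{-2}e^{i\theta}\mathsf r$ is smooth in $t\leq0$ with values in $\Sch$, and it vanishes to infinite order at $t=0$. The solution of the Schr\"odinger equation with this source and zero data at $t=0$ has the same properties. In the variables $(s,y)$ it therefore belongs to $S^{-\infty}(\Sch)$. We subtract it from $\tilde U$.
\end{proof}

The second kind is the radiation. For $\varrho\approx1$ and bounded $y$, the explicit kernel shows that $\mathcal G(\tau,\varrho,\cdot)=e^{i\tau\Delta}\chi(\cdot/\varrho)$ satisfies
\beq\label{ker}
|\partial_\tau^l\partial_\varrho^j\partial_y^m\mathcal G|\les\langle\tau\rangle^{-\frac n2-l}.
\eeq
Since $n\geq3$, the functions
\[
G_\nu=i\int_0^\infty e^{i\nu\sigma}e^{i\sigma\Delta}\chi\,d\sigma,\qquad \nu>0,
\]
are locally bounded with all derivatives, uniformly in $\nu$. Taking Fourier transforms gives
\beq\label{cnu}
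c(\nu):=\int\chi\,\im G_\nu\,d\mu=c_n\,\nu^{\frac{n-2}2}|\hat\chi(\sqrt\nu)|^2,\qquad c_n>0 .
\eeq

\begin{p1}\label{rad}
Let $k_0$ be large and let $\nu_k\approx e^{-\sqrt k}$ for $k\geq k_0$. Let $\nu\in S^0$ be real and equal to $\nu_k$ on $I_k$, and let $\vartheta'=-\nu$. Put
\[
a=\sum_{k\geq k_0}a_k,\qquad a_k=A_k1_{I_k}s^{-\frac12}\psi(\log s),\qquad 0\leq A_k\les\nu_k^{-\frac n4}.
\]
There is a function $v=e^{i\vartheta}V(s,y)$, smooth in $t<0$ with values in $\Sch$, such that $L_{-\nu}V=-a\chi$ and
\beq\label{radloc}
V\in S^{-\frac12}_{loc},\qquad V-\sum_ka_kG_{\nu_k}\in S^{-\frac32}_{loc},
\eeq
\beq\label{radbes}
\sup_{t<0}\|v(t)\|_{\Bes}<\infty .
\eeq
\end{p1}

\begin{proof}
On $I_k$ every power of $\nu_k^{-1}$ is $O(s^\epsilon)$ for all $\epsilon>0$. In particular $a\in S^{-\frac12}$. We start from the retarded solutions
\[
v_k(t)=i\int_{s'<s}a_k(s')e^{i\vartheta(s')}e^{i(t-t(s'))\Delta}\chi\big(\cdot/\lambda(s')\big)\,ds' .
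\]
At any time $t<0$ only finitely many of them are nonzero.

\emph{The tails.} For $t\geq t_k:=t(e^{k+\frac12})$ the function $v_k$ is a free wave. Consider it on
\[
\mathcal R_k=\{t_k\leq t\leq0,\ |x|\leq e^{-k/2}\}.
\]
There $t-t(s')\approx e^{-k}$ on the support of $a_k$, and the phase of the Schr\"odinger kernel is bounded. Each $s'$ derivative of the factor multiplying $e^{i\vartheta(s')}$ gains $e^{-k}$, and each $(t,x)$ derivative loses at most $e^k$. An integration by parts thus gains $e^{-k}\nu_k^{-1}$. Hence all derivatives of $v_k$ are $O(e^{-Nk})$ on $\mathcal R_k$, for every $N$.

It follows that $W=\sum_k\eta(e^{k/2}|x|)v_k(0,x)$ belongs to $C_0^\infty$. We define
\[
v=\sum_kv_k-e^{it\Delta}W .
\]
The free wave $\sum_{k\leq K}v_k-e^{it\Delta}W$ is bounded in every $C^m(\mathcal R_K)$, uniformly in $K$. Its $x$ derivatives at the origin are $O(e^{-NK})$ for every $N$, and by the equation so are all its derivatives there. By Taylor's formula it is $O(e^{-NK})$, with all derivatives, on the part of $\mathcal R_K$ where $|x|\les e^{-K}$. Thus the completed emissions, together with $-e^{it\Delta}W$, contribute $O(s^{-N})$ to $V$ and its derivatives for bounded $y$.

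\emph{The current emission.} For $s\in I_k$ we have
\[
e^{-i\vartheta}v_k-a_kG_{\nu_k}=i\int_0^\infty e^{i\nu_k\sigma}H\,d\sigma,\qquad
H=a_k(s-\sigma)\mathcal G(\tau,\varrho,y)-a_k(s)\mathcal G(\sigma,1,y),
\]
where $\tau=\lambda(s)^{-2}\int_{s-\sigma}^s\lambda^2$ and $\varrho=\lambda(s-\sigma)/\lambda(s)$. The first term of $H$ is supported in $\sigma\leq s/2$. There $\tau/\sigma$ and $\varrho$ are comparable to $1$, they equal $1$ at $\sigma=0$, and each $(s,\sigma)$ derivative of them gains $s^{-1}$. By \eqref{ker},
\[
|\partial_s^j\partial_\sigma^l\partial_y^mH|\les A_ks^{-\frac32-j}\langle\sigma\rangle^{1-\frac n2-l}.
\]
One integration by parts in $\sigma$, which costs $\nu_k^{-1}$, proves \eqref{radloc}.

\emph{The critical norm.} The norm is scale invariant, so we may rescale $x$ by $e^{-k}$. Let now $\varrho=e^k\lambda(s')\in[e^{-1},1]$ and $\tau=e^{2k}t(s')$, so that $d\tau=\varrho^2ds'$. Up to a factor of modulus one, the Fourier transform of the rescaled $v_k$ is
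\[
\Upsilon(\xi)=\int_{s'<s}a_k(s')\,e^{i(\tau|\xi|^2-\nu_ks')}\varrho^n\hat\chi(\varrho\xi)\,ds' .
\]
If $|\xi|^2\geq20\nu_k$, the derivative of the phase is comparable to $|\xi|^2$. One integration by parts gives
\[
|\Upsilon|\les\nu_k^{-1}A_ke^{-k/2}\langle\xi\rangle^{-N}\les e^{-k/3}\langle\xi\rangle^{-N}.
\]
If $|\xi|^2\leq20\nu_k$, we expand $\hat\chi(\varrho\xi)=\sum d_j\varrho^{2j}|\xi|^{2j}$, where $\sum|d_j|<\infty$. Each term is a Fourier transform in $\tau$, evaluated at $|\xi|^2$. Plancherel's theorem gives
\[
\int_{|\xi|^2\leq20\nu_k}|\Upsilon|^2d\xi\les\nu_k^{\frac{n-2}2}\int a_k^2\,ds=\nu_k^{\frac{n-2}2}A_k^2\les\nu_k^{-1}.
\]
Therefore, uniformly in $t$,
\[
\|v_k(t)\|_{\Bes}\les\nu_k^{\frac n4-\frac12}+e^{-k/3}.
\]
This is summable because $n\geq3$, and \eqref{radbes} follows.
\end{proof}

\section{Definition of the profile}\label{DP}

The two phases are $\theta=(\theta_1,\theta_2)\in\T^2$. The $j$-th component of our maps carries the factor $e^{i\ell_j\cdot\theta}$, where
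\[
\ell_1=\ell_2=(1,0),\quad \ell_3=(0,1),\quad \ell_4=(2,0),\quad \ell_5=(-1,0),\quad \ell_6=(1,-1).
\]
The unperturbed frequency vector is $\omega_0=(1,1)$. The profile has the form
\beq\label{Phi}
\Phi(\theta,\beta,y)=\big(e^{i\ell_j\cdot\theta}\Phi_j\big)_{j=1}^6,\qquad
(\Phi_j)=(f_1\cos\beta,\ f_1\sin\beta,\ f_1,\ f_2,\ f_3,\ 0),
\eeq
with real functions $f_j(y)$. The parameter $\beta$ lets the target record the time. The sixth component is reserved for the radiation.

\begin{p1}\label{prof}
There are a compact interval $\I\subset(0,\infty)$, smooth functions $\chi\geq0$ and $h^0\geq0$ supported in $\I$, with $\chi\not\equiv0$, a constant $c>0$, and real radial Schwartz functions $f_1,f_2,f_3$ with the following properties.

a) We have $(1-\Delta)f_1=(2-\Delta)f_2=\chi$ and $(\Delta+1)f_3=c\chi$. The function $f_3$ is a multiple of $\mathsf J$ to the left of $\I$, and it vanishes to the right of $\I$.

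b) We have
\beq\label{h0}
\tfrac12y^{2-2n}\partial_y(y^{2n-2}h^0)=\chi\,(2f_1'+f_2'-cf_3').
\eeq

c) $\Phi$ is injective and nowhere zero on $\T^2\times[-1,1]\times[0,\infty)$. For $y\in\I$ its four partial derivatives are linearly independent over $\C$.
\end{p1}

\begin{proof}
Let $y_0$ be the first zero of $\mathsf J$, and note that $\mathsf J'<0$ on $(0,y_0]$. Take $\chi$ positive exactly in the interior of an interval $\I$ of small length $\epsilon$, with $\int\chi\,dy=1$. By translating it across $y_0$ we arrange that $\int\chi\mathsf J\,d\mu=0$.

Define $f_1,f_2>0$ by a). Let $f_3=cf$, where $f$ solves $(\Delta+1)f=\chi$ and vanishes to the right of $\I$. The Wronskian of $f$ and $\mathsf J$ vanishes to the left of $\I$, which proves a). For small $\epsilon$, variation of constants shows that $f>0$ and $f'<0$ on $\I$, except at its right endpoint. Hence $f$ decreases strictly from $y=0$ up to that endpoint, and $f_1$ decreases strictly from there on. Thus $\Phi$ determines $y$, and then its first three components determine $\theta$ and $\beta$.

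The regular and the decaying radial solutions of $\Delta\kappa=\kappa$ are
\[
\kappa_-(y)=\int_{-1}^1e^{yx}(1-x^2)^{\frac{n-3}2}dx,\qquad
\kappa_+(y)=\int_1^\infty e^{-yx}(x^2-1)^{\frac{n-3}2}dx .
\]
These formulas show that $0<\kappa_-'/\kappa_-<1$, and that $\mathsf l=-\kappa_+'/\kappa_+$ is decreasing and larger than $1$.

As $\epsilon\to0$, the function $f_j$, $j=1,2$, tends to a continuous function which is a positive multiple of $\kappa_-(\sqrt jy)$ for $y<y_0$ and of $\kappa_+(\sqrt jy)$ for $y>y_0$. The derivative of this limit jumps by $-1$ at $y_0$. Let $\bar f_j>0$ be its value and $q_j$ its left derivative there. Then
\beq\label{qj}
0<q_j<\tfrac12,\qquad \frac{1-q_2}{\bar f_2}=\sqrt2\,\mathsf l(\sqrt2y_0)<2\,\mathsf l(y_0)=2\,\frac{1-q_1}{\bar f_1}.
\eeq
Put $\sigma(y)=\int_0^y\chi\,dy$. Integrating the equations across $\I$, we obtain, uniformly on $\I$,
\beq\label{thin}
f_j=\bar f_j+o(1),\quad f_j'=q_j-\sigma+o(1),\quad f=o(1),\quad f'=\sigma-1+o(1).
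\eeq

We choose $c$ so that
\[
\int y^{2n-2}\chi\,(2f_1'+f_2'-c^2f')\,dy=0 .
\]
By \eqref{thin} this gives $c^2=3-4q_1-2q_2+o(1)$, which is positive by \eqref{qj}. Then \eqref{h0} has a solution $h^0$ supported in $\I$, and
\[
2f_1'+f_2'-c^2f'=(3+c^2)(\tfrac12-\sigma)+o(1).
\]
Integrating from the nearer endpoint of $\I$ shows that $h^0\geq0$ where $\sigma\leq\frac14$ or $\sigma\geq\frac34$. In between, $h^0=(3+c^2)\sigma(1-\sigma)+o(1)>0$. This proves b).

For the independence in c) we remove the phases and factor out $\partial_{\theta_2}\Phi$ and $\partial_\beta\Phi$. It remains to see that $(f_1,2f_2,-f_3)$ and $(f_1',f_2',f_3')$ are not parallel. In the limit \eqref{thin}, the third components would force $\sigma=1$, and the first two would then contradict \eqref{qj}. By compactness they are not parallel on $\I$ when $\epsilon$ is small.
\end{proof}

We define the actions and the energy of the profile by
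\[
M_0=\frac12\sum_j\ell_j\int|\Phi_j|^2d\mu\in\R^2,\qquad E_0=\frac12\int\big(|\partial_y\Phi|^2+h^0\big)d\mu>0 .
\]
They do not depend on $\beta$. The right side of \eqref{h0} equals $-\sum_j\langle(\Delta-\ell_j\cdot\omega_0)\Phi_j,\partial_y\Phi_j\rangle$. Multiplying \eqref{h0} by $y$ and integrating against $d\mu$, we obtain the Pohozaev identity
\beq\label{poh}
n\,\omega_0\cdot M_0+(n-2)E_0=0 .
\eeq

\section{Conservation Laws}\label{CL}

We now construct the map $u$. The radiation is chosen first. The conservation laws then determine the frequencies of the remaining components.

By \eqref{poh} we have $\omega_0\cdot M_0\neq0$, while $\omega_0\cdot\ell_6=0$. Hence there is $\mathbf n\in\R^2$ with $\mathbf n\cdot M_0=0$ and $\mathbf n\cdot\ell_6=-1$. For large $k$ let
\[
m_k=\lceil e^{\sqrt k}\rceil,\qquad p_k=(m_k+1,-m_k)\in\Z^2,\qquad \nu_k=(m_k-\mathbf n_1)^{-1}.
\]
Let $\nu=\nu_k$ on $I_k$, and interpolate between these intervals with a fixed smooth step in $\log s$. Then $\nu$ is flat, and $\bar\omega=\omega_0+\nu\mathbf n$ satisfies
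\beq\label{res}
\bar\omega\cdot M_0=\omega_0\cdot M_0,\qquad \bar\omega\cdot\ell_6=-\nu,\qquad \bar\omega\cdot p_k=0\ \text{ on }I_k .
\eeq

We apply Proposition \ref{rad} with $A_k^2=(n-2)E_0/(\nu_kc(\nu_k))$. This is allowed by \eqref{cnu}, since $\hat\chi(0)>0$. The radiation enters the conservation laws through
\[
P=-a\int\langle\chi,iV\rangle d\mu,\qquad
Q=a\int\langle\chi,\Lambda V-i\nu V\rangle d\mu,\qquad
N=-a\int\langle\chi,y\partial_yV\rangle d\mu .
\]
Let $P_0=a^2c(\nu)=(n-2)E_0b/\nu$. By \eqref{radloc},
\[
P-P_0\in S^{-2},\qquad Q-\nu P_0\in S^{-2},\qquad N\in S^{-1}.
\]
By \eqref{poh} and \eqref{res}, the vector $P_0\ell_6-nbM_0$ is orthogonal to $\bar\omega$. On $I_k$ it can therefore be written as
\[
P_0\ell_6-nbM_0=\varepsilon p_k .
\]
This defines $\varepsilon\in S^{-1}$, supported in the interiors of the intervals $I_k$. Set
\[
M=M_0+\lambda^{-n}\ell_6\int_s^\infty\lambda^n(P-P_0),\qquad
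E=E_0+\lambda^{2-n}\int_s^\infty\lambda^{n-2}(Q-\nu P_0).
\]
Then $M-M_0$ and $E-E_0$ belong to $S^{-1}$, and
\beq\label{ME}
M'-nbM+P\ell_6=\varepsilon p_k,\qquad E'-(n-2)bE+Q=0 .
\eeq
The true frequency vector is the multiple $\omega=\varkappa\bar\omega$ defined by
\beq\label{vir}
n\,\omega\cdot M+(n-2)E+N=0 .
\eeq
By \eqref{poh} and \eqref{res} we have $\varkappa-1\in S^{-1}$. Thus $\omega-\omega_0$ is flat, and $\omega\cdot p_k=0$ on $I_k$. Let $\Theta(s)$ be a primitive of $\omega$.

We can now define the components $U_j(s,y)$. Write $L_j=L_{\ell_j\cdot\omega}$.

\begin{itemize}
\item For $j=1,2,3,4$ we use Proposition \ref{core} a), with $\varpi=\ell_j\cdot\omega$ and with the amplitudes $\cos\beta$, $\sin\beta$, $1$, $1$.

\item For $j=5$, recall that $f_3=C\mathsf J$ to the left of $\I$. Let $U$ be given by Proposition \ref{core} b), with $\varpi=\ell_5\cdot\omega$ and $y_*=\max\I$. We set $U_5=f_3+C\zeta(U-\mathsf J)$, where the smooth real function $\zeta(y)$ equals $1$ to the left of $\I$ and $0$ to its right.

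\item We set $U_6=e^{i(\vartheta-\ell_6\cdot\Theta)}V$. The derivative of this phase is $\nu(\varkappa-1)\in S^{-1}$, so $U_6\in S^{-\frac12}_{loc}$.
\end{itemize}

For all $j$, the difference $U_j-\Phi_j$ is flat for bounded $y$, and $L_jU_j$ is supported in $\I$. For $j\leq5$ the difference is flat with values in $\Sch$, and $\im U_j\in S^{-1}(\Sch)$. We define
\beq\label{defu}
\Psi(\theta,\beta,y)=\big(e^{i\ell_j\cdot\theta}U_j\big)_{j=1}^6,\qquad u(t,x)=\Psi\big(\Theta(s),\beta(s),|x|/\lambda(s)\big).
\eeq
By \eqref{radbes} and scale invariance,
\beq\label{bounds}
\sup_t\|u(t)\|_{\Bes}<\infty,\qquad \|\nabla u(t)\|_{L^\infty}\gtrsim\lambda^{-1}\approx|t|^{-1}.
\eeq
It remains to find a metric for which $u$ solves \eqref{SM}.

In the variables $(\theta,\beta,y)$ the derivative $\lambda^2\partial_t$ is represented by
\[
D=\omega\cdot\partial_\theta+\beta'\partial_\beta+by\partial_y .
\]
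Both $\Psi$ and $D$ extend smoothly to $\beta\leq0$, by $\Phi$ and $\omega_0\cdot\partial_\theta$. The error in the Euclidean equation is $iD\Psi+\Delta\Psi=(e^{i\ell_j\cdot\theta}L_jU_j)_j$. Its tangential part is the one-form
\[
F=\langle iD\Psi+\Delta\Psi,d\Psi\rangle=F_\theta\cdot d\theta+F_\beta\,d\beta+F_y\,dy .
\]
The coefficients are independent of $\theta$ and supported in $\I$. The functions $F_\theta$, $F_\beta$ and $F_y+\chi(2f_1'+f_2'-cf_3')$ are flat.

For $j\leq5$, integration by parts gives
\begin{align*}
\int\langle L_jU_j,iU_j\rangle d\mu&=(\partial_s-nb)\,\frac12\int|U_j|^2d\mu,\\
\int\langle L_jU_j,(\Lambda+i\ell_j\cdot\omega)U_j\rangle d\mu&=-(\partial_s-(n-2)b)\,\frac12\int|\partial_yU_j|^2d\mu,\\
\int\langle L_jU_j,y\partial_yU_j\rangle d\mu&=\int\Big(\frac{n-2}2|\partial_yU_j|^2+\frac n2\,\ell_j\cdot\omega\,|U_j|^2+\langle i\partial_sU_j,y\partial_yU_j\rangle\Big)d\mu .
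\end{align*}
Define
\[
m=M-\frac12\sum_{j\leq5}\ell_j\int|U_j|^2d\mu,\qquad
\mathsf e=E-\frac12\sum_{j\leq5}\int|\partial_yU_j|^2d\mu,
\]
\[
r=\sum_{j\leq5}\int\langle i\partial_sU_j,y\partial_yU_j\rangle d\mu .
\]
Then $m$ is flat. Each term of $r$ contains one $s$ derivative and one imaginary part, so $r\in S^{-2}$. From \eqref{ME} and \eqref{vir} we obtain
\begin{align}
m'-nbm+\int F_\theta\,d\mu&=\varepsilon p_k,\label{c1}\\
n\,\omega\cdot m+(n-2)\mathsf e+\int yF_y\,d\mu&=r,\label{c2}\\
\mathsf e'-(n-2)b\,\mathsf e&=\int F(D)\,d\mu.\label{c3}
\end{align}
These identities allow us to cancel $F$ by changing the symplectic form and the metric induced on the image of $\Psi$.

\begin{p1}\label{tan}
There are a one-form $\alpha$ and a symmetric two-tensor $h$ in the variables $(\theta,\beta,y)$, supported in $\{y\in\I\}$, with the following properties. The tensors $\alpha$ and $h-h^0dy^2$ are flat. For $X\in\{\partial_{\theta_1},\partial_{\theta_2},\partial_\beta,\partial_y\}$ we have
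\beq\label{taneq}
d\alpha(D,X)+\dv h(\partial_y,X)-\tfrac12Xh_{yy}+F(X)=0
\eeq
at all points with $\theta=\Theta(s)$ and $s$ large.
\end{p1}

\begin{proof}
We first find $\alpha=\alpha_\theta\cdot d\theta+\alpha_ydy$ and coefficients $h_{yy},h_{y\theta},h_{y\beta}$, independent of $\theta$, which solve
\begin{align}
\tfrac12y^{2-2n}\partial_y(y^{2n-2}h_{yy})&=\omega\cdot\partial_y\alpha_\theta-\partial_s\alpha_y-F_y,\label{ey}\\
\dv h_{y\theta}&=\varepsilon p_k\chi_1-\Lambda\alpha_\theta-F_\theta,\label{et}\\
\dv h_{y\beta}&=\omega\cdot\partial_\beta\alpha_\theta+by\,\partial_\beta\alpha_y+\tfrac12\partial_\beta h_{yy}-F_\beta .\label{eb}
\end{align}
The other coefficients of $h$ are zero. Apart from the term $\varepsilon p_k\chi_1$, these are the equations \eqref{taneq}.

Choose $\chi_0,\chi_1,\chi_2\in C_0^\infty(\I)$ with
\[
\int y\chi_0\,d\mu=\int\chi_1\,d\mu=\int y^{n-1}\chi_2'\,d\mu=1,\qquad \int\chi_2\,d\mu=0 .
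\]
The two conditions on $\chi_2$ are independent because $n\neq2$. Set
\[
\alpha_y=\chi_0\int_s^\infty r,\qquad \alpha_\theta=m\chi_1+(\varsigma,0)\chi_2 .
\]
Since $r\in S^{-2}$, the function $\alpha_y$ is flat. We choose $\varsigma(s)$ so that the right side of \eqref{ey} has zero integral against $y^{n-1}d\mu$. By \eqref{h0}, $\varsigma$ is flat. Then \eqref{ey} has a solution supported in $\I$, and $h_{yy}-h^0$ is flat. Integrating \eqref{ey} against $y\,d\mu$ and using \eqref{c2} gives
\[
\frac12\int h_{yy}\,d\mu=\mathsf e .
\]

The right sides of \eqref{et} and \eqref{eb} are flat. To solve these equations with support in $\I$, we need both right sides to have zero integral against $d\mu$. For \eqref{et} this is \eqref{c1}. For \eqref{eb}, the integral multiplied by $\beta'$ is
\[
\omega\cdot m'-br+\mathsf e'-\beta'\int F_\beta\,d\mu .
\]
By \eqref{c3}, \eqref{c1} and \eqref{c2}, used in this order, it equals
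\[
\omega\cdot\Big(m'+\int F_\theta\,d\mu\Big)+b\Big((n-2)\mathsf e+\int yF_y\,d\mu-r\Big)=\varepsilon\,\omega\cdot p_k=0 .
\]

Finally we use the resonance. On $I_k$ the quantity $p_k\cdot\Theta$ is a constant, say $\mathsf c_k$. We add to $h_{yy}$ the function
\[
2\varepsilon\chi_1\sin(p_k\cdot\theta-\mathsf c_k).
\]
It is flat with all its $\theta$ derivatives, because $\varepsilon\in S^{-1}$ and $|p_k|\les e^{\sqrt k}$. At $\theta=\Theta(s)$ it vanishes together with its $y$ and $\beta$ derivatives, while its $\theta$ gradient is $2\varepsilon p_k\chi_1$. This cancels the extra term in \eqref{et}.
\end{proof}

\section{Construction of the metric}\label{CM}

Let $\I'$ be a slightly larger open interval containing $\I$, and let $\beta_1>0$ be small. By Proposition \ref{prof} c),
\[
\Sigma=\Psi\big(\T^2\times(-\beta_1,\beta_1)\times\I'\big)
\]
is an embedded submanifold of $\C^6$ with $T\Sigma\cap iT\Sigma=0$. The first five components of $\Psi-\Phi$ tend to zero uniformly in $y$ as $\beta\to0$. We may therefore assume that, for $|\beta|<\beta_1$, the images of $\{y\in\I\}$ and $\{y\notin\I'\}$ are a positive distance apart.

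We regard $D$ and $\partial_y$ as vector fields on $\Sigma$. For a real function $K$ and a vector field $X$ near $\Sigma$, define on $\Sigma$
\[
\mathcal E_K(X)=\Omega_K(D,X)+\dv g_K(\partial_y,X)-\tfrac12(\mathcal L_Xg_K)(\partial_y,\partial_y).
\]
This expression is tensorial in $X$ and linear in $K$. When $g_K$ is a metric,
\[
\mathcal E_K(X)=g_K\Big(iD\Psi+\nabla_y\partial_y\Psi+\frac{n-1}y\partial_y\Psi,\ X\Big).
\]
Hence $u$ solves \eqref{SM} for $y\in\I'$ exactly when $\mathcal E_K=0$ along $\theta=\Theta(s)$. For tangent $X$, the value $\mathcal E_K(X)$ depends only on the restrictions of $\Omega_K$ and $g_K$ to $T\Sigma$, and $\mathcal E_{|Z|^2}(X)=F(X)$.

Let $\mathcal W$ be the orthogonal complement of $T\Sigma\oplus iT\Sigma$. We parametrize a tubular neighborhood of $\Sigma$ by
\[
Z=q+\mathsf N,\qquad q\in\Sigma,\qquad \mathsf N=iv+v',\quad v\in T_q\Sigma,\quad v'\in\mathcal W_q .
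\]
We add to $|Z|^2$ three terms, of degrees one, two and three in $\mathsf N$.

The first is $\phi_1=-4\alpha(v)$. Since $\Omega_{\phi_1}=-\frac14d(d\phi_1\circ i)$, its restriction to $T\Sigma$ is $d\alpha$.

The second is $\phi_2=2\tilde h(v,v)$, where $\tilde h=h-g_{\phi_1}|_{T\Sigma}$. On $T\Sigma$ we have $\Omega_{\phi_2}=0$ and $g_{\phi_2}=\tilde h$. By Proposition \ref{tan}, the form $\mathcal E_{|Z|^2+\phi_1+\phi_2}$ vanishes on tangent vectors along $\theta=\Theta(s)$.

The third is $\phi_3=dy(v)^2\,\xi(\mathsf N)$, where $\xi$ is a linear form on the bundle $iT\Sigma\oplus\mathcal W$. It vanishes to third order on $\Sigma$. Hence $\mathcal E_{\phi_3}$ is zero on tangent vectors, and for $X=iv+v'$ we have
\[
\mathcal E_{\phi_3}(X)=-\tfrac18D^3\phi_3(X,i\partial_y,i\partial_y)=-\tfrac14\big(\xi(X)+2\xi(i\partial_y)\,dy(v)\big).
\]
The right side is an invertible linear function of $\xi$. We choose $\xi$ so that $\mathcal E_{|Z|^2+\phi_1+\phi_2+\phi_3}$ vanishes on $iT\Sigma\oplus\mathcal W$. Then $\xi$ is smooth and supported in $\{y\in\I\}$.

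It remains to cut off these terms without losing positivity. Write
\[
\phi_1+\phi_2+\phi_3=\phi^\sharp+\phi^\flat,\qquad \phi^\sharp=2h^0dy(v)^2+\phi_3 .
\]
The function $\phi^\flat$ is flat. For small $\delta$ and $|\mathsf N|<1$ let $\eta_\delta=\eta(\log\delta/\log|\mathsf N|)$. This cutoff equals $1$ near $\Sigma$, is supported in $|\mathsf N|\leq\delta$, and satisfies
\[
|\mathsf N||D\eta_\delta|+|\mathsf N|^2|D^2\eta_\delta|\les|\log\delta|^{-1}.
\]
We define
\[
K=|Z|^2+\eta_\delta\,\eta(\beta/\beta_1)\,\phi^\sharp+\eta_\delta\,\eta(\beta/\beta_2)\,\phi^\flat .
\]
As $\delta\to0$, the Hessian of the second term is a nonnegative multiple of the square of a linear form, up to an error which tends to zero uniformly. Here we use $h^0\geq0$. For fixed $\delta$, the third term tends to zero in $C^2$ as $\beta_2\to0$, by flatness. We choose first $\delta$ and then $\beta_2$ small. Then $g_K$ is a smooth K\"ahler metric on $\C^6$. It is Euclidean outside a compact set, and also near the image of $\{y\notin\I',\ |\beta|<\beta_1\}$.

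\begin{proof}[Proof of Theorem \ref{T1}]
Let $s$ be large. If $y\in\I'$, all the cutoffs equal $1$ near the point $u(t,x)$, so $\mathcal E_K=0$ there and \eqref{SM} holds. If $y\notin\I'$, the metric is Euclidean near $u(t,x)$, and \eqref{SM} holds because $L_jU_j=0$. Thus $u$ is a Schr\"odinger Map on an interval $[-T,0)$. It is smooth in time with values in $\Sch$, and it satisfies \eqref{bounds}. We translate time by $T$.
\end{proof}

\section{Wave Maps}\label{WS}

The notation of this section is independent of the previous ones. We take $n=3$, and we let $t>0$ be the time remaining before blow-up.

We represent $\HH^2$ as the half plane $\{w=Y+iX,\ X>0\}$ with the metric $X^{-2}|dw|^2$. With $\Box=\partial^\alpha\partial_\alpha=-\partial_t^2+\Delta$, equation \eqref{WM} becomes
\beq\label{hp}
\Box\log X=-X^{-2}\partial^\alpha Y\partial_\alpha Y,\qquad \Box Y=2\,\partial^\alpha(\log X)\,\partial_\alpha Y .
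\eeq
Dilations of the half plane are isometries, so we can look for solutions of the form
\[
w=t^\gamma\big(Y(\rho)+iX(\rho)\big),\qquad \rho=|x|/t .
\]
We introduce
\[
z=(A,B,C)=\Big(\frac{\rho Y}X,\ \frac{\rho X'}X,\ \frac{Y'}X\Big)
\]
and write a dot for $\rho\partial_\rho$. Then \eqref{hp} becomes
\beq\label{ode}
\begin{aligned}
\dot A&=A(1-B)+\rho^2C,\\
\dot B&=-B-\rho^2C^2+\frac{\gamma^2A^2-\gamma\rho^2(1+2AC)}{1-\rho^2},\\
\dot C&=(B-2)C+\frac{\gamma A(2B-\gamma-1)}{1-\rho^2}.
\end{aligned}
\eeq
Conversely, given a solution of \eqref{ode}, define $X>0$ by $\dot X=BX$ and put $Y=AX/\rho$. The first equation gives $Y'=CX$, and the other two give \eqref{hp}.

We need a solution which is regular both at $\rho=0$ and at $\rho=1$. For $\gamma=1$ we have the constant solution $z_*=(1,1,0)$, which corresponds to $w=t+i|x|$. It is regular on the light cone but singular on the axis. The solutions which are regular on the axis spiral around it, and we use the spiral and the parameter $\gamma$ to match them with solutions regular on the cone.

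We use the classical Briot--Bouquet theorem in the following form. Let $f(x,z,p)$ and $z_0(p)$ be analytic, with $f(0,z_0(p),p)=0$. Assume that $\partial_zf(0,z_0(p_0),p_0)$ has no eigenvalue in $\{1,2,\dots\}$. Then for $p$ near $p_0$ the problem
\[
x\,\partial_xz=f(x,z,p),\qquad z(0)=z_0(p),
\]
has a unique solution analytic near $x=0$, and this solution is jointly analytic in $(x,p)$. After a dilation of $x$, this is the implicit function theorem in the space of series $\sum z_jx^j$ with $\sum j|z_j|<\infty$. It gives three families of solutions, for $\gamma$ near $1$.

\emph{The singular solutions.} At $\rho=0$ the right side of \eqref{ode} vanishes at $(\gamma^{-1},1,1-\gamma)$. Its linearization $\mathsf L_\gamma$ there has the eigenvalues
\[
-\tfrac12\pm i\mu,\quad -1,\qquad\text{where } \mu=\tfrac{\sqrt7}2 .
\]
The eigenvector for $-1$ is $(0,0,1)$. We obtain a solution $z^s(\rho;\gamma)$ starting from this point, analytic in $(\rho^2,\gamma)$, with $z^s(\cdot\,;1)=z_*$.

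\emph{The solutions regular on the cone.} Both numerators in \eqref{ode} vanish at $\rho=1$ if
\[
z(1)=\Big(p,\ \frac{\gamma+1}2,\ \frac{\gamma p^2-1}{2p}\Big).
\]
In the variable $x=1-\rho$ the eigenvalues are $0$ and $\pm i\gamma p$. For $p$ near $1$ we obtain solutions $z^c(\rho;\gamma,p)$, analytic across $\rho=1$, with $z^c(\cdot\,;1,1)=z_*$. For $\gamma=1$ they are explicit:
\beq\label{expl}
z^c=\Big(\frac{p^2+1}{2p}+\frac{p^2-1}{2p}\rho,\ 1,\ \frac{p^2-1}{2p\rho}\Big),\qquad
\partial_pz^c\big|_{p=1}=(\rho,0,\rho^{-1}).
\eeq
For parameters close to $1$, both $z^s$ and $z^c$ extend to $\rho=\frac12$.

\emph{The solutions regular on the axis.} Put $\rho=\epsilon\xi$, $A=\xi\tilde A$, $C=\xi\tilde C$ and $x=\xi^2$. The system for $(\tilde A,B,\tilde C)$ is analytic in $(x,\epsilon^2,\gamma)$. At $x=0$ it has the equilibrium $(1,0,-\frac13\gamma(\gamma+1))$, with eigenvalues $0,-\frac12,-\frac32$. We obtain solutions $z^r(\rho;\gamma,\epsilon)$. For these, $X$ and $Y$ are analytic functions of $\rho^2$ near $0$, and $Y(0)/X(0)=\epsilon^{-1}$.

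No two eigenvalues of $\mathsf L_\gamma$ differ by a nonzero even integer. By the method of Frobenius, the linearization of \eqref{ode} at $z^s$ has a fundamental matrix $\mathsf P_\gamma(\rho)\rho^{\mathsf L_\gamma}$, where $\mathsf P_\gamma(0)=I$ and $\mathsf P$ is analytic in $(\rho^2,\gamma)$. Let $\zeta_0$ be an eigenvector of $\mathsf L_1$ for $-\frac12+i\mu$, and put $\zeta=\mathsf P_1(\frac12)\zeta_0$. The next result describes the spiral.

\begin{p1}\label{spiral}
For every large $R$ there is $c_R\in\C$ with $|c_R|\approx1$ such that the following holds. If $(\gamma,\epsilon)$ is close enough to $(1,0)$, depending on $R$, then $z^r$ extends to $\rho=\frac12$, and there
\beq\label{sp}
z^r-z^s=(2\epsilon)^{\frac12}\Big(\re\big(c_R(2R\epsilon)^{-i\mu}\zeta\big)+O(R^{-\frac12})+o(1)\Big).
\eeq
The implicit constants are independent of $R$, and $o(1)$ refers to the limit $(\gamma,\epsilon)\to(1,0)$ with $R$ fixed.
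\end{p1}

\begin{proof}
At $(\gamma,\epsilon)=(1,0)$ the third family gives a solution $z^0(\xi)$ of the autonomous system
\[
\dot A=A(1-B),\qquad \dot B=A^2-B,\qquad \dot C=(B-2)C+2A(B-1),
\]
with $A>0$ and with $A\to0$ as $\xi\to0$. The first two equations are those of Emden's isothermal sphere. The function
\[
\tfrac12(B-1)^2+\tfrac12A^2-\log A
\]
is proper on $\{A>0\}$, and its derivative along the flow is $-(B-1)^2$. Hence $z^0$ is global, and $(A,B)\to(1,1)$ by LaSalle's principle. The third equation then gives $C\to0$.

The linearization at $z_*$ shows that $|z^0(R)-z_*|\les R^{-\frac12}$. The vector $(A-1,B-1)$ never vanishes, and in a suitable Euclidean norm the logarithmic derivative of its length is $-\frac12+O(\xi^{-\frac12})$. Its length at $\xi=R$ is therefore comparable to $R^{-\frac12}$. We can thus write
\[
z^0(R)-z_*=R^{-\frac12}\re(c_R\zeta_0)+c_R'(0,0,1),\qquad |c_R|\approx1 .
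\]

Let $d=\mathsf P_\gamma^{-1}(z^r-z^s)$ and $\rho_1=R\epsilon$. By continuous dependence, $d(\rho_1)=z^0(R)-z_*+o(1)$. As long as $d$ is small and $\rho\leq\frac12$, we have
\[
\dot d=\mathsf L_\gamma d+O(|d|^2).
\]
Also $\|\sigma^{\mathsf L_\gamma}\|\les\sigma^{-\frac12}$ for $\sigma\geq1$. For large $R$, Duhamel's formula and a continuity argument give $|d(\rho)|\les|d(\rho_1)|(\rho_1/\rho)^{\frac12}$ on $[\rho_1,\frac12]$, and then
\[
d(\rho)=(\rho/\rho_1)^{\mathsf L_\gamma}d(\rho_1)+O\big(|d(\rho_1)|^2(\rho_1/\rho)^{\frac12}\big).
\]
The eigenvalues of $\mathsf L_\gamma$ are independent of $\gamma$, and its eigenprojections are continuous in $\gamma$. Setting $\rho=\frac12$ gives \eqref{sp}.
\end{proof}

The matching requires one nondegeneracy property, which we prove in the Appendix.

\begin{l1}\label{nd}
The function $\partial_\gamma z^s(\rho;1)$, defined for $0\leq\rho<1$, has no analytic extension across $\rho=1$.
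\end{l1}

\begin{proof}[Proof of Theorem \ref{T2}]
Let $\Xi(\gamma,p)=z^c(\frac12;\gamma,p)-z^s(\frac12;\gamma)$. Then $\Xi(1,1)=0$, and $\partial_p\Xi(1,1)\neq0$ by \eqref{expl}.

Suppose that $\partial_\gamma\Xi=c\,\partial_p\Xi$ at $(1,1)$. Then $\partial_\gamma z^s$ and $\partial_\gamma z^c-c\,\partial_pz^c$ solve the same inhomogeneous linear system and agree at $\rho=\frac12$. They are therefore equal, which contradicts Lemma \ref{nd}. Hence the image of $d\Xi(1,1)$ is a plane $\Pi$.

The independent vectors $\re\zeta$ and $\im\zeta$ do not both lie in $\Pi$. Otherwise $\partial_p\Xi$ would be a combination of them, and the solution $(\rho,0,\rho^{-1})$ of the linearized system would be $O(\rho^{-\frac12})$ as $\rho\to0$.

We can thus choose linear coordinates on $\R^3$ in which
\[
\Xi=(\gamma-1,\ p-1,\ 0)+O\big(|\gamma-1|^2+|p-1|^2\big),\qquad \zeta_3\neq0 .
\]
Fix $R$ so large that the term $O(R^{-\frac12})$ in \eqref{sp} is at most $\frac12|c_R\zeta_3|$. Take $\epsilon_1$ such that $c_R(2R\epsilon_1)^{-i\mu}\zeta_3$ is real and positive; there are arbitrarily small such numbers. Consider the continuous map
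\[
(\gamma,p,\epsilon)\mapsto(z^c-z^r)(\tfrac12)=\Xi-(z^r-z^s)(\tfrac12)
\]
on the box
\[
|\gamma-1|\leq K\epsilon_1^{\frac12},\qquad |p-1|\leq K\epsilon_1^{\frac12},\qquad e^{-\pi/\mu}\epsilon_1\leq\epsilon\leq\epsilon_1 .
\]
We choose $K$ large and then $\epsilon_1$ small. By \eqref{sp}, each of the three components has opposite signs on the corresponding pair of faces. The Poincar\'e--Miranda theorem gives a zero in the box.

For these parameters $z^r=z^c$. The profile $Y+iX$ is then an analytic function of $\rho^2$ for $0\leq\rho<1+\delta$, for some $\delta>0$, and $X>0$. So $w$ is a smooth wave map in $\{|x|<(1+\delta)t\}$, and
\[
|\partial_tw(t,0)|_{\HH^2}=\frac{\gamma\sqrt{1+\epsilon^{-2}}}{t}.
\]
Since $\epsilon$ can be arbitrarily small, replacing $t$ by $1-t$ proves a).

For b), regard $w$ as a wave map in $n$ space dimensions which depends only on $(x_1,x_2,x_3)$. Multiply the Cauchy data of $(\log X,Y)$ at the initial time by a cutoff which equals $1$ near the closed unit ball of $\R^n$ and is supported in $|x|<1+\delta$. The new data are smooth, and outside a ball they are constant with zero velocity. By finite speed of propagation for \eqref{hp}, any smooth solution with these data agrees with $w$ in the cone $|x|\leq1-t$. It cannot be smooth at the vertex.
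\end{proof}

\section{Appendix}

We prove Lemma \ref{nd}. Let $(a,b,c)=\partial_\gamma z^s(\cdot\,;1)$. Differentiating \eqref{ode} at $\gamma=1$, $z=z_*$ gives
\[
\dot a=-b+\rho^2c,\qquad (1-\rho^2)(\dot b+b)=2+2a-\rho^2-2\rho^2c,\qquad (1-\rho^2)(\dot c+c)=2b-1 .
\]
In the variable $\rho^2$, the only finite singular points of this linear system are $0$ and $1$. If the solution extended analytically across $\rho=1$, its Taylor series $\sum(a_j,b_j,c_j)\rho^{2j}$ would have radius of convergence larger than one. We show that its coefficients do not decay exponentially.

We have $(a_0,b_0,c_0)=(-1,0,-1)$. Put $\mathsf b_j=(2j+1)b_j$ and $\mathsf c_j=(2j+1)c_j$. For $j\geq1$ the first equation gives $2ja_j=c_{j-1}-b_j$. The other two then become
\[
\Big(1+\frac1{j(2j+1)}\Big)\mathsf b_j=\mathsf b_{j-1}-\frac{\mathsf c_{j-1}}j-\delta_{j1},\qquad
\mathsf c_j=\mathsf c_{j-1}+\frac{2\,\mathsf b_j}{2j+1}.
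\]
In particular $(\mathsf b_1,\mathsf c_1)=(0,-1)$. For $j\geq2$ the step from $j-1$ to $j$ is a product of two invertible triangular matrices, so $(\mathsf b_j,\mathsf c_j)$ never vanishes. This product has the form
\[
I+\frac1j\begin{pmatrix}0&-1\\1&0\end{pmatrix}+O(j^{-2}),
\]
so it changes Euclidean lengths by a factor $1+O(j^{-2})$. Hence $\mathsf b_j^2+\mathsf c_j^2$ has a positive limit, and $|b_j|+|c_j|\approx j^{-1}$. This proves the lemma.

\end{document}
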